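\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\sH}{\mathscr H}
\newcommand{\sS}{\mathscr S}
\newcommand{\sZ}{\mathscr Z}
\newcommand{\bb}{\mathbf b}
\newcommand{\be}{\mathbf e}
\newcommand{\bU}{\mathbf U}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Validity of the axisymmetric steady Prandtl expansion\\ up to separation}
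\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We justify the Prandtl expansion, to any order, for steady axisymmetric
Navier--Stokes flows with swirl in a circular pipe with a no-slip wall.
The outer flow may be any smooth axisymmetric Euler flow with positive
axial velocity, and the pipe may have any length on which the Prandtl
layer stays attached. We assume no smallness, no monotonicity or
concavity of the layer, and no sign of the pressure gradient. The
linearized problem with mixed inlet and outlet conditions is shown to be
stable uniformly in the viscosity if and only if the linearized
Bragg--Hawthorne operator is injective. These results extend a theorem of
Guo, Li, Ma and Zhang on short pipes and outer flows with constant axial
velocity.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\bU=U\be_x+V\be_r+\Theta\be_\theta$ be an axisymmetric velocity field
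in the pipe $\mathcal C_L=(0,L)\times B_2$, where $B_n$ is the unit ball of
$\mathbb R^n$. We are interested in the limit $\e\to0$ of
\begin{equation}\label{NS}
 \bU\cdot\nabla\bU+\nabla P=\e\Delta\bU,\qquad \nabla\cdot\bU=0,\qquad
 \bU|_{r=1}=0.
\end{equation}
Guo, Li, Ma and Zhang \cite{GLMZ} justified Prandtl's description of this
limit when the outer flow is $\be_x+rK(r)\be_\theta$ and $L$ is small. Our
purpose is to remove both restrictions.

Put $\delta=\sqrt\e$, $Y=1-r$ and $y=Y/\delta$. We represent axisymmetric
divergence-free fields as
\[
 \bU[G,S]=(2G+rG_r)\,\be_x-rG_x\,\be_r+rS\,\be_\theta .
\]
The outer flow $\mathbf u_e=u_e\be_x+v_e\be_r+rS_e^0\be_\theta=\bU[G_e^0,S_e^0]$
is any smooth axisymmetric steady Euler flow on
$[0,x_e)\times\overline{B_2}$, $x_e\le\infty$, such that
\begin{equation}\label{Hyp1}
 u_e>0,\qquad v_e|_{r=1}=0 .
\end{equation}
On the wall, $G_e^0$ and $S_e^0$ are constants, denoted by $\gamma$ and
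$\kappa$. With $U_w(x)=u_e(x,1)$, the Prandtl system is
\begin{equation}\label{Prandtl}
\left\{\begin{aligned}
 &\bar u\bar u_x+\bar w\bar u_y-\bar u_{yy}=U_wU_w',\qquad
   \bar w=-\textstyle\int_0^y\bar u_x,\\
 &\bar u\bar S_x+\bar w\bar S_y-\bar S_{yy}=0,\\
 &(\bar u,\bar S)|_{y=0}=0,\quad (\bar u,\bar S)|_{y=\infty}=(U_w,\kappa),\quad
  (\bar u,\bar S)|_{x=0}=(U_{\rm in},S_{\rm in}).
\end{aligned}\right.
\end{equation}
We assume that $U_{\rm in}-U_w(0)$ and $S_{\rm in}-\kappa$ are Schwartz
functions on $[0,\infty)$, that the corner compatibility conditions hold to
all orders (see Section~\ref{ss:leading}), and that
\begin{equation}\label{Hyp2}
 U_{\rm in}(y)>0\quad(y>0),\qquad U_{\rm in}'(0)>0 .
\end{equation}
Let $[0,x_*)$ be the maximal interval on which Oleinik's solution $\bar u$
exists with positive wall shear. One has $x_*=x_e$ if $U_w'\ge0$
\cite{OS}. An adverse pressure gradient can make the layer separate at
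$x_*<x_e$ \cite{DM,SWZ}.

For $L<x_*$, Section~\ref{sec:profiles} provides Euler profiles
$(G_e^i,S_e^i)(x,r)$ and rapidly decaying Prandtl profiles
$(\Phi^i,S_p^i)(x,y)$, all independent of $\e$, with
$\Phi^0_y=\bar u-U_w$ and $S_p^0=\bar S-\kappa$. Let $\chi$ be a smooth
cutoff with $\chi=1$ on $[0,\frac14]$ and $\chi=0$ on $[\frac12,\infty)$.
The expansion of order $N$ is
$u_s\be_x+v_s\be_r+rs_s\be_\theta=\bU[G_s,s_s]$, where
\begin{equation}\label{ansatz}
\begin{aligned}
 G_s&=\sum_{i=0}^N\delta^i\bigl(G_e^i-\delta\chi(Y)\Phi^i\bigr)
        +\delta^{N+1}\chi(Y)\Phi^N(x,0),\\
 s_s&=\sum_{i=0}^N\delta^i\bigl(S_e^i+\chi(Y)S_p^i\bigr).
\end{aligned}
\end{equation}
We use the end conditions of \cite{GLMZ}:
\begin{align}
 (U,V_x,\Theta)&=(u_s,v_{s,x},rs_s)&&\text{at }x=0,\label{inlet}\\
 (V,V_{xx},\Theta_x)&=(v_s,v_{s,xx},rs_{s,x})&&\text{at }x=L.\label{outlet}
\end{align}

\begin{theorem}[Main result]\label{thm:main}
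Under the above assumptions, let $0<L<x_*$ and $N\ge5$. There are
$\e_0,C>0$ such that, for $0<\e\le\e_0$, problem \eqref{NS}, \eqref{inlet}
has an axisymmetric solution in $\mathcal C_L$ with
\begin{equation}\label{error}
 \|U-u_s\|_\infty+\|V-v_s\|_\infty\le C\e^{\frac N2-\frac54},\qquad
 \|\Theta-rs_s\|_\infty\le C\e^{\frac N2-1}.
\end{equation}
In particular,
\begin{equation}\label{leading}
 \bigl\|\bU-\mathbf u_e-(\bar u-U_w)\be_x-(\bar S-\kappa)\be_\theta
 \bigr\|_{L^\infty(\mathcal C_L)}\le C\sqrt\e .
\end{equation}
\end{theorem}

The second theorem says exactly when the outlet conditions can be added in
a uniformly stable way. Let $\cA=\p_x^2+\p_r^2+\frac3r\p_r$ and
$\psi=r^2G_e^0$. There are smooth functions $\Gamma,H$ for which the outer
flow satisfies the Bragg--Hawthorne equations (Lemma~\ref{lem:factor})
\begin{equation}\label{BH}
 r^2S_e^0=\Gamma(\psi),\qquad \cA G_e^0+r^{-2}(\Gamma\Gamma')(\psi)=H(\psi).
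\end{equation}
Set $\cV=(\Gamma\Gamma')'(\psi)-r^2H'(\psi)$. We call $L$ \emph{resonant}
if
\[
 (\cA+\cV)g=0,\qquad g|_{x=0}=g_x|_{x=L}=g|_{r=1}=0
\]
has a nonzero solution in $\sH$. The spaces $\sH,\sZ$ and the norm
$\|\cdot\|_\e$ are defined in Section~\ref{ss:notation}.

\begin{theorem}[Outlet conditions and stability]\label{thm:outlet}
Let $0<L<x_*$ and $N\ge5$.
\begin{enumerate}
\item[(i)] If $L$ is not resonant, the linear stability estimate
\eqref{stable}, with $\beta=0$, holds uniformly for small $\e$. The solution
in Theorem~\ref{thm:main} can be chosen to satisfy \eqref{outlet} as well.
For some $c>0$, it is then the only solution $\bU[G_s+g,s_s+s]$ with
$(g,s)\in\sZ$ and $\|(g,s)\|_\e\le c\e^{9/4}$.
\item[(ii)] If $L$ is resonant, there is no sequence $\e\to0$ along which
\eqref{stable}, with $\beta=0$, holds with a uniform constant.
\end{enumerate}
\end{theorem}

\begin{remark}[The setting of \cite{GLMZ}]
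For $\mathbf u_e=\be_x+rK(r)\be_\theta$ we have $x_*=\infty$, so
Theorem~\ref{thm:main} holds for every $L$. Here $\cV=2K(2K+rK')$. By
separation of variables the resonant lengths form the discrete set
\[
 \bigl\{(k+\tfrac12)\pi\mu_j^{-1/2}:\ k=0,1,2,\dots,\ \mu_j>0\bigr\},
\]
where $\mu_j$ are the radial Dirichlet eigenvalues of $\Delta+\cV$ in
$B_4$. If $K\equiv\kappa$, this set is empty exactly when $2|\kappa|$ is at
most the first positive zero of $J_1$. For $N=8$, \eqref{error} gives the
rates $\e^{11/4}$ and $\e^3$ of \cite[Theorem~1.1]{GLMZ}. We take infinitely
compatible data for convenience. The remainder analysis uses only
Theorem~\ref{thm:approx}, with finitely many derivatives, and so it also
applies to the approximate solution of \cite{GLMZ}.
\end{remark}

\begin{remark}[The positivity assumption]
The condition $u_e>0$ cannot simply be dropped. Take a swirl-free shear flow
that vanishes for $r<\frac12$, and place in its core Gavrilov's compactly
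supported axisymmetric Euler flow with swirl \cite{Gav}. For axisymmetric
solutions of \eqref{NS}, $r\Theta$ obeys the maximum principle away from
the axis. Hence this Euler flow is not a locally uniform limit of such
solutions.
\end{remark}

\subsection{Notation}\label{ss:notation}

As in \cite{GLMZ}, scalar functions of $(x,r)$ are regarded as functions on
$\Omega=(0,L)\times B_4$ that are radial in $\xi\in B_4$, with $r=|\xi|$.
From now on $\nabla$ and $\dv$ act in $(x,\xi)$. We write
\[
 D=r\p_r,\qquad \cL=\Delta_\xi,\qquad \cA=\p_x^2+\cL,\qquad
 |f|_2^2=f_{xx}^2+2f_{xr}^2+(\cL f)^2,\qquad \varrho=Y+\delta .
\]
The inner product and norm of $L^2(\Omega)$ are $(\cdot,\cdot)$ and
$\|\cdot\|$. Subscripts such as $x=0$ indicate integration over a part of
the boundary. Constants in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on
the data, $L$ and $N$. They never depend on $\e$ or on the parameter
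$\lambda$ of Section~\ref{sec:prelim}. Constants depending on $\lambda$ are
written $C_\lambda$.

We use the following spaces of radial functions:
\begin{align*}
 \sH&=\{s\in H^2(\Omega): s|_{x=0}=s_x|_{x=L}=s|_{r=1}=0\},\\
 \sZ&=\{g\in H^4(\Omega)\cap\sH: g_{xx}|_{x=0}=g_{xxx}|_{x=L}=g_r|_{r=1}=0\}
       \times\sH,
\end{align*}
and we put
\[
 \|(g,s)\|_\e=\delta\|g\|_{H^2}+\delta^3\|g\|_{H^4}
   +\delta\|s\|_{H^1}+\delta^2\|s\|_{H^2}.
\]
Odd reflection at $x=0$ and even reflection at $x=L$ turn elements of these
spaces into functions of the same regularity on
$(\mathbb R/4L\mathbb Z)\times B_4$, which has no corners. Standard elliptic
theory therefore gives three facts. The operator $\cA$ on $\sH$ is
self-adjoint with compact resolvent. The map $(g,s)\mapsto(\cA^2g,\cA s)$ is
an isomorphism of $\sZ$ onto the radial pairs in $L^2\times L^2$. Pairs that
are smooth on $\overline\Omega$ are dense in $\sZ$.

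\subsection{Overview of the proof}\label{ss:overview}

Let $\bb[G]=(2G+DG,-G_x\xi)$, so that $\dv\bb[G]=-2G_x$. Define
\begin{equation}\label{N}
\begin{aligned}
 \cN_1(G,S)&=\e\cA^2G-\bb[G]\cdot\nabla\cA G-\p_x(S^2),\\
 \cN_2(G,S)&=\dv(S\bb[G])-\e\cA S .
\end{aligned}
\end{equation}
The momentum residual of $\bU[G,S]$ has azimuthal component $r\cN_2$, and
its curl has azimuthal component $r\cN_1$. Thus the Navier--Stokes equations
become $\cN=(\cN_1,\cN_2)=0$. Write $\bb_s=\bb[G_s]$ and
$\bb_e=\bb[G_e^0]$. For $(g,s)\in\sZ$ we study
\begin{equation}\label{lin}
\left\{\begin{aligned}
 &\e\cA^2g-\bb_s\cdot\nabla\cA g-\bb[g]\cdot\nabla\cA G_s-2\p_x(s_ss)
   -\bb_e\cdot\nabla(\beta g)=F_1,\\
 &\dv(s\bb_s)+\dv(s_s\bb[g])-\e\cA s=F_2,
\end{aligned}\right.
\end{equation}
where $\beta$ is a fixed smooth radial function. For $\beta=0$ this is the
linearization of $\cN$ at $(G_s,s_s)$. Set $h=g_x$, $q=h/u_s$ and
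\begin{align*}
 \cD={}&\|\nabla q\|+\|q/Y\|+\delta\bigl\|\sqrt{u_s}\,|q|_2\bigr\|
   +\|Y\cL g\|\\
   &+\|s\|+\|\sqrt{u_s}\,s_x\|+\|Ys_r\|+\delta\|\nabla s\|,\\
 \cF={}&\cF[F_1,F_2]=\|F_1\|+\delta^{-1}\|F_2\| .
\end{align*}
The stability estimate in Theorem~\ref{thm:outlet} is
\begin{equation}\label{stable}
 \cD+\|(g,s)\|_\e\le C\cF\qquad\text{for all }(g,s)\in\sZ .
\end{equation}

In \cite{GI,GLMZ} the error terms of the quotient estimates are absorbed by
powers of $L$. We replace the smallness of $L$ by three steps.

First, we use the weight $e^{-\lambda\phi}$, where $\lambda$ is large and
the level sets of $\phi$ are orthogonal to the Euler streamlines. Such a
weight cannot give coercivity, because the outer problem is partly elliptic.
It does give the G\aa rding inequality
\begin{equation}\label{Garding}
 \cD\lesssim\cF+\|q\|
\end{equation}
for every $L<x_*$.

Second, the term $\|q\|$ is compact relative to $\cD$, uniformly in $\e$. A
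sequence that violates \eqref{stable} therefore has a nonzero limit. This
limit no longer involves the boundary layer, and it lies in the kernel of
$\cA+\cV+\beta$. This explains why the shape of the Prandtl profile plays no
role.

Third, by unique continuation the kernel can be removed with a function
$\beta$ supported in any prescribed slice of the pipe. We solve in a
slightly longer pipe, with $\beta$ supported beyond $x=L$, and restrict the
solution to $\mathcal C_L$.

\subsection{Other works}

The closest work is \cite{GLMZ}. We take from it the five-dimensional
formulation, the end conditions, the reflection argument, the form of the
truncation and the use of Agmon's inequality in the nonlinear step.

In the plane, Guo and Nguyen \cite{GN} treated a moving wall, and Guo and
Iyer \cite{GI} a short stationary wall. The quotient of the normal velocity
by $u_s$, the favorable wall term in the viscous estimate and the
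interpolation inequality \eqref{interp} come from \cite{GI}. Gao and Zhang
\cite{GZ1} used a quotient multiplier with the decreasing weight $L-x$. They
reached arbitrary $L$ for monotone concave layers under shear or nearly
shear outer flows, and in \cite{GZ2} they allowed general outer flows for
small $L$. Our weighted estimate builds on these multipliers. Iyer and
Masmoudi \cite{IM} treated the semi-infinite plate near the Blasius flow,
and Gao and Xin \cite{GX} a class of convergent channels. See
\cite{GM,CWZ} for forced periodic shear layers and \cite{MWWWW} for strong
suction. We know of no earlier result, planar or axisymmetric, that covers a
general attached layer on its whole interval of existence.

Higher regularity of Oleinik's solutions was proved by Guo and Iyer
\cite{GIreg} and, by the maximum principle for favorable pressure gradients,
by Wang and Zhang \cite{WZ}. We include a proof of the version that we need.
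The planar form of the factorization in Lemma~\ref{lem:factor} is used to
construct Euler correctors in \cite{Iyer,GZ1}. For columnar flows, $\mu_1=0$
is Benjamin's critical state \cite{Ben}, and the first resonance is the
finite-pipe critical swirl of Wang and Rusak \cite{WR}. Removing a compact
term by a uniqueness theorem is a classical device.

\section{Construction of the profiles}\label{sec:profiles}

In this section $L<x_*$ is arbitrary. For the main theorems we carry out the
construction on a fixed interval $[0,L']$, $L<L'<x_*$, and restrict it. Let
$\sS$ be the space of smooth functions of $(x,y)$, $y\ge0$, whose
derivatives of all orders decay faster than any power of $y$, uniformly in
$x$.

\subsection{The leading Prandtl profiles}\label{ss:leading}

Compatibility means that the $x$-derivatives of $(\bar u,\bar S)$ at $x=0$,
computed recursively from \eqref{Prandtl}, are smooth up to $y=0$ and vanish
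there. Extend $U_w$ smoothly to $x<0$. By Borel's lemma there are then
$u^\circ\in U_w+\sS$ and $S^\circ\in\kappa+\sS$, defined for $-1\le x\le L$,
that vanish at $y=0$, take the entrance data and solve \eqref{Prandtl} to
infinite order at $x=0$.

Oleinik's theorem \cite[Theorem~2.1.1]{OS} gives, for small $L$, a classical
solution on $[0,L]$ with
\begin{equation}\label{Ole}
 \bar u\sim\min\{y,1\},\qquad \bar u_y,\bar u_{yy}\text{ bounded and continuous},
 \qquad \bar u\to U_w\text{ uniformly as }y\to\infty .
\end{equation}
If $U_w'\ge0$, it does so for every $L<x_e$. The number $x_*$ is maximal
such that \eqref{Ole} holds for all $L<x_*$.

We begin with a linear lemma. Put
$\mathcal P_kZ=\bar u(\bar uZ_x+\bar wZ_y-Z_{yy})-k\bar u_yZ_y$.

\begin{lemma}\label{lem:layer}
Suppose that $\bar u-U_w\in\sS$ and $\bar u\sim\min\{y,1\}$. Let
$k\in\{2,3\}$, let $c$ be bounded together with all its derivatives, and let
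$f\in\sS$. Then $\mathcal P_kZ+cZ=f$ has a solution $Z\in\sS$. If $f$
vanishes to infinite order at $x=0$, one can take $Z|_{x=0}=0$.
\end{lemma}

\begin{proof}
Use $U_w(x)y$ as the new normal variable. The drift $\bar w$ is replaced by
$U_w'y\bar u+U_w\bar w$, which is bounded with all its derivatives. Let
$\mu=\tanh y$. After multiplication by $\mu^k/(U_w^2\bar u)$ the equation
takes the form
\[
 a\mu^{k+1}Z_x-(\mu^kZ_y)_y+b\mu^kZ_y+c\mu^{k-1}Z=\mu^{k-1}f,
\]
with new $c$ and $f\in\sS$. Here $a\gtrsim1$, and $a,b,c$ are bounded with
all their derivatives. Extend these functions to $-1\le x\le L$, with $f=0$
near $x=-1$. If $f$ is flat at $x=0$, take $f=0$ for $x<0$.

For $\rho=(1+y^2)^J$ let
\[
 \|Z\|_{0}^2=\int_0^\infty\rho\mu^{k+1}Z^2dy,\qquad
 \|Z\|_{1}^2=\int_0^\infty\rho\mu^k(Z_y^2+Z^2)dy .
\]
Since $k>1$, Hardy's inequality gives
$\int\rho\mu^{k-2}Z^2\lesssim\|Z\|_1^2$. Hence
$\int\rho\mu^{k-1}Z^2\le\eta\|Z\|_1^2+C_\eta\|Z\|_0^2$ for every $\eta>0$.
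Test the equation with $\rho\zeta$, imposing no condition at $y=0$. The
resulting spatial form and all its $x$-derivatives are bounded in
$\|\cdot\|_1$, and the form is at least $\frac12\|Z\|_1^2-C\|Z\|_0^2$ on the
diagonal. Take Galerkin approximations with $Z|_{x=-1}=0$, differentiate $j$
times in $x$ and test with $\rho\,\p_x^jZ$. Gronwall's inequality and
induction on $j$ give a solution with $\sup_x\|\p_x^jZ\|_1<\infty$ for all
$j$. The estimate for $j=0$ gives uniqueness, so $Z$ does not depend on $J$.
In the flat case $Z=0$ for $x\le0$.

For $y\ge1$ the equation now gives rapid decay of all derivatives. At $y=0$
the weak formulation says that $\mu^kZ_y$ vanishes. Integrating the equation
from $y=0$ gives
\[
 Z_y(x,y)=\int_0^1t^{k-1}\mathcal K(x,y,t)\,
   \bigl(a\mu^2Z_x+cZ-f\bigr)(x,ty)\,dt
\]
with $\mathcal K$ smooth. The energy bounds give $|\p_x^jZ|\lesssim y^{-1}$
near $y=0$ for all $j$. One use of the formula improves this to a
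logarithmic bound, and a second gives continuity. Each further use gains one
$y$-derivative.
\end{proof}

Direct computation with \eqref{Prandtl} gives
\begin{equation}\label{conj1}
 (\bar u\p_x+\bar w\p_y-\p_y^2)(\bar uZ)=\mathcal P_2Z+U_wU_w'Z .
\end{equation}
For the linearized Prandtl operator
$\mathcal P\Psi=\bar u\Psi_{xy}+\bar u_x\Psi_y+\bar w\Psi_{yy}-\bar u_y\Psi_x-\Psi_{yyy}$
it gives
\begin{equation}\label{conj2}
 \mathcal P\Bigl(\bar u\int_0^yZ\Bigr)=\mathcal P_3Z+(2U_wU_w'-\bar u_{yy})Z .
\end{equation}

\begin{proposition}[Leading profiles]\label{prop:leading}
For $L<x_*$ we have $\bar u-U_w\in\sS$, and \eqref{Prandtl} has a solution
with $\bar S-\kappa\in\sS$.
\end{proposition}

\begin{proof}
Extend $\bar u$ by $u^\circ$ to $-a\le x\le0$, with $a>0$ small. In the von
Mises variables $\tau=\int_0^y\bar u$ and $W=\bar u^2$,
\begin{equation}\label{vM}
 W_x-\sqrt W\,W_{\tau\tau}=F,\qquad W\sim\min\{\tau,1\}.
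\end{equation}
Here $F-(U_w^2)'$ is zero for $x\ge0$ and is twice the residual of $u^\circ$
for $x\le0$. By compatibility it is a smooth function of $(x,\sqrt\tau)$,
rapidly decaying with all its derivatives. By \eqref{Ole},
$W_\tau=2\bar u_y$ and $W_x=2\bar u_{yy}+F$ are bounded. Interior parabolic
regularity shows that $W$ is smooth for $\tau>0$. For $\tau\ge1$, comparison
with $Ce^{Cx}\tau^{-J}$ and interior estimates show that $W-U_w^2$ decays
rapidly with all its derivatives.

We claim that $W_j=\p_x^jW$ satisfies $|W_j|\lesssim\tau$ for $\tau\le1$.
This holds for $j=0$, and it holds for all $j$ where $x\le0$. Assume it up
to order $j$. Differentiating $W^{-1/2}(W_x-F)=W_{\tau\tau}$ gives
\begin{equation}\label{Wj}
 W^{-1/2}(W_{j+1}+\Pi_j)=\p_\tau^2W_j,
\end{equation}
where $\Pi_j$ is a polynomial in $W_i$ and $W_i/W$, $1\le i\le j$, and in
the $x$-derivatives of $F$. On cylinders of size $\tau^{3/2}\times\tau$,
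these equations rescale to uniformly parabolic ones. Interior $L^p$ and
Schauder estimates then give $|W_{j+1}|\lesssim\tau^{-1/2}$.

Let $Z=t^{-1}(W_j(x,\tau)-W_j(x-t,\tau))$ with $t>0$ small. The difference
quotient of \eqref{Wj} gives, uniformly in $t$,
\[
 |Z_x-\sqrt WZ_{\tau\tau}|\lesssim1+|Z|/\tau+|W_{j+1}(x-t,\tau)| .
\]
For $j=0$ this uses the boundedness of $W_1$. Let $b(\tau)\gtrsim\tau$ be
concave, with $\tau/b\to0$ as $\tau\to0$. Since $|Z|\le C_t\tau$, the
function $|Z|/b$ attains its maximum $M$ on $[-\frac a2,L]\times(0,\tau_0]$.
If it does so at $x=-\frac a2$ or $\tau=\tau_0$, then $M\le C(\tau_0)$.
Otherwise, at the maximum point,
\[
 M\sqrt\tau\,|b''|\lesssim1+Mb/\tau+|W_{j+1}(x-t,\tau)| .
\]
Take $b=\tau^{3/4}$ and fix $\tau_0$ small. Then $M\lesssim1$, and letting
$t\to0$ shows that $W_{j+1}$ is bounded. Next take
$b=\tau-\tau^{5/4}+\eta\tau^{3/4}$. Again $M\lesssim1$, uniformly in
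$\eta>0$. Letting $\eta,t\to0$ proves the claim for $j+1$.

Put $z=\sqrt\tau$ and $\Lambda(x,z)=W/\tau$. For $z\le1$ we have
$\Lambda\sim1$, and all $x$-derivatives of $\Lambda$ are bounded.
Integrating $(\tau W_\tau-W)_\tau=\tau W_{\tau\tau}$ gives
\[
 \Lambda_z(x,z)=4\int_0^1t^2\bigl[\Lambda^{-1/2}(z^2\Lambda_x-F)\bigr](x,tz)\,dt .
\]
By induction $\Lambda$ is smooth up to $z=0$. Since
$y=2\int_0^z\Lambda^{-1/2}$ and $\bar u=z\sqrt\Lambda$, we obtain
$\bar u-U_w\in\sS$.

Finally, $(\bar u\p_x+\bar w\p_y-\p_y^2)S^\circ$ belongs to $\sS$ and is
flat at $x=0$. Lemma~\ref{lem:layer} and \eqref{conj1} give the solution
$\bar S=S^\circ+\bar uZ$.
\end{proof}

\subsection{Euler correctors}

By \eqref{Hyp1}, every integral curve of $\bb_e$ runs from $x=0$ to $x=L$.
The function $\psi$ is constant on these curves and $\psi_r=ru_e$. Hence
curves that start at a positive distance from the wall stay at a positive
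distance from it.

\begin{lemma}[Factorization]\label{lem:factor}
There are smooth $\Gamma,H$ satisfying \eqref{BH}. For radial
$g\in H^1(\Omega)$, with $\Gamma'=\Gamma'(\psi)$,
\begin{equation}\label{factor}
 \dv(S_e^0\bb[g])=-\dv(\Gamma'g\,\bb_e),\qquad
 \bb[g]\cdot\nabla\cA G_e^0+2\p_x(S_e^0\Gamma'g)=\bb_e\cdot\nabla(\cV g).
\end{equation}
\end{lemma}

\begin{proof}
Smooth radial functions are smooth functions of $(x,r^2)$, and
$\p\psi/\p(r^2)=u_e/2>0$. A smooth radial function that is constant along
$\bb_e$ is therefore a smooth function of $\psi$. Since
$\dv(S\bb[G])=r^{-2}\bb[G]\cdot\nabla(r^2S)$, this gives $\Gamma$, with
$\Gamma(0)=0$. Extend $\Gamma$ smoothly to $\mathbb R$. For any $G$, any
function $H$ and $S=r^{-2}\Gamma(r^2G)$, we have $\dv(S\bb[G])=0$ and
\[
 \bb[G]\cdot\nabla\cA G+\p_x(S^2)
 =\bb[G]\cdot\nabla\bigl(\cA G+r^{-2}(\Gamma\Gamma')(r^2G)-H(r^2G)\bigr).
\]
For $G=G_e^0$ the left side is zero, so $H$ can be chosen to make the last
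bracket vanish. Now put $G=G_e^0+tg$ with $g$ smooth, and differentiate both
identities at $t=0$. This gives \eqref{factor}, which extends to $H^1$ by
density.
\end{proof}

We use the classical unique continuation theorem \cite{Aro}: an
$H^2_{\rm loc}$ solution of $\Delta g+\cV g=0$ in a connected open set, with
$\cV$ bounded, is zero if it vanishes on a nonempty open subset.

\begin{lemma}[Removing a kernel]\label{lem:detune}
Consider $\cA$ on $\sH$, or on the radial functions in $H^2\cap H_0^1$ of a
periodic cylinder $\mathbb T\times B_4$. Let $\cV$ and $\beta_0\ge0$ be
smooth and radial, with $\beta_0\not\equiv0$. Then $\cA+\cV+t\beta_0$ is
invertible for all small $t>0$.
\end{lemma}

\begin{proof}
Otherwise there are $t_n\downarrow0$ and kernel elements $g_n$ with
$\|g_n\|=1$. They are bounded in $H^2$, so a subsequence converges in $L^2$
to some $g\ne0$ with $(\cA+\cV)g=0$. By symmetry $t_n(\beta_0g_n,g)=0$.
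Hence $(\beta_0g,g)=0$, which contradicts unique continuation.
\end{proof}

\begin{proposition}[Euler profiles]\label{prop:Euler}
For smooth radial $f_1,f_2$ on $\overline\Omega$, the system
\[
 \bb_e\cdot\nabla\cA g+\bb[g]\cdot\nabla\cA G_e^0+2\p_x(S_e^0s)=f_1,\qquad
 \dv(s\bb_e+S_e^0\bb[g])=f_2
\]
has a smooth radial solution on $\overline\Omega$ with any prescribed smooth
wall value of $g$.
\end{proposition}

\begin{proof}
Solve the transport equations $\dv(\sigma\bb_e)=f_2$ and
$\bb_e\cdot\nabla f=f_1-2\p_x(S_e^0\sigma)$ with zero data at $x=0$. By
\eqref{factor}, it suffices to solve $(\cA+\cV)g=f$ and to set
$s=\Gamma'g+\sigma$. Extend $\cV$, $f$ and the wall value smoothly to a
periodic cylinder of period $2L$. By Lemma~\ref{lem:detune}, we can change
$\cV$ outside $0\le x\le L$ so that the Dirichlet problem is uniquely
solvable. Its solution is smooth, and we restrict it to $\overline\Omega$.
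\end{proof}

\subsection{Coefficient equations and the inner profiles}

Insert the formal series
\[
 G=\sum_{i\ge0}\delta^i(G_e^i-\delta\Phi^i),\qquad
 S=\sum_{i\ge0}\delta^i(S_e^i+S_p^i),\qquad \Phi^i,S_p^i\in\sS,
\]
in \eqref{N}. With $\Phi^{-1}=0$, the no-slip condition holds if, on the
wall,
\begin{equation}\label{match}
 G_e^{i+1}=\Phi^i,\qquad \Phi^i_y=2\Phi^{i-1}-(2+D)G_e^i,\qquad S_p^i=-S_e^i .
\end{equation}

Consider first the terms without an inner factor. At order $\delta^i$,
$i\ge1$, they give the system of Proposition~\ref{prop:Euler} for
$(G_e^i,S_e^i)$, with sources determined by earlier Euler profiles.

In the other terms, expand $r$ and the Euler profiles at $Y=\delta y$. Write
$G=\gamma-\delta\Psi$, $u=2\gamma+\Psi_y$ and $w=-\Psi_x$. Then
\begin{equation}\label{inner}
 \delta\cN_1=\p_y(uu_x+wu_y-u_{yy})+\delta(\cdots),\qquad
 \cN_2=uS_x+wS_y-S_{yy}+\delta(\cdots),
\end{equation}
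where the omitted expressions contain only nonnegative powers of $\delta$.
By \eqref{match}, the coefficient of $\delta^i$ in $\Psi$ is
$\hat\Phi^i=\Phi^i-\Phi^i(x,0)$ plus a polynomial in $y$ determined by
$G_e^0,\dots,G_e^i$. Each coefficient in \eqref{inner} is a polynomial in
$y$, coming from the outer terms, plus an element of $\sS$. We require the
latter to vanish.

At order zero this holds by \eqref{Prandtl}, with
$\Phi^0=-\int_y^\infty(\bar u-U_w)$ and $S_p^0=\bar S-\kappa$. At order
$i\ge1$, after one integration from $y=\infty$, it becomes
\begin{equation}\label{innerI}
 \mathcal P\hat\Phi^i=f^i,\qquad
 (\bar u\p_x+\bar w\p_y-\p_y^2)S_p^i=\tilde f^i .
\end{equation}
The sources belong to $\sS$. They depend on the Euler profiles of order at
most $i$ and the inner profiles of order less than $i$. In addition,
$\tilde f^i$ depends on $\Phi^i$.

Suppose that all profiles of order less than $i$ are known.
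Proposition~\ref{prop:Euler} gives $(G_e^i,S_e^i)$ with wall value
$\Phi^{i-1}(x,0)$. Next subtract from $\hat\Phi^i$ a compactly supported
function that vanishes at $y=0$ and has the normal derivative required by
\eqref{match}. By \eqref{conj2} and Lemma~\ref{lem:layer}, the remaining
problem has a solution $\bar u\int_0^yZ$ with $Z\in\sS$. This function
vanishes to second order at $y=0$, and its $y$-derivative is in $\sS$. Set
$\Phi^i=-\int_y^\infty\hat\Phi^i_y$. Finally, $S_p^i$ is obtained in the same
way from \eqref{conj1}. This constructs the profiles of all orders.

\subsection{Estimates for the approximate solution}

\begin{theorem}[Approximate solution]\label{thm:approx}
For small $\e$, the field $\bU[G_s,s_s]$ vanishes on the wall,
$u_s\sim Y/\varrho$, and for all $j,k\ge0$
\begin{equation}\label{approx}
 |\p_x^j\nabla_\xi^k(G_s-G_e^0)|+\varrho\,|\p_x^j\nabla_\xi^k(s_s-S_e^0)|
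 \lesssim\delta\varrho^{-k},\qquad
 \cF[\cN(G_s,s_s)]\lesssim\delta^N .
\end{equation}
Consequently,
\begin{equation}\label{bounds}
\begin{gathered}
 |\p_x^j\nabla_\xi^k(u_s,s_s,\nabla_\xi G_s)|\lesssim\varrho^{-k},\qquad
 |\p_x^j(u_s,s_s)|\lesssim u_s,\\
 |\p_x^jv_s|\lesssim rY,\qquad
 \Bigl|\frac{v_s}{u_s}-\frac{v_e}{u_e}\Bigr|\lesssim\delta .
\end{gathered}
\end{equation}
\end{theorem}

\begin{proof}
The wall conditions follow from \eqref{ansatz} and \eqref{match}. The first
bound in \eqref{approx} follows from the decay of the inner profiles.

The difference $u_s-\bar u(x,Y/\delta)$ vanishes on the wall and has a
bounded $Y$-derivative, so it is $O(Y)$. Hence $u_s\sim\min\{y,1\}$ for
$Y\le Y_0$, if $Y_0$ and $\delta$ are small. For $Y\ge Y_0$ we have
$u_s=u_e+O(\delta)\sim1$.

In $\cN(G_s,s_s)$, the terms without a decaying inner factor sum to
$O(\delta^{N+1})$. The other terms are smaller than any power of $\delta$
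where $\chi\ne1$. Where $\chi=1$, their Taylor coefficients in
\eqref{inner} vanish through order $\delta^N$. Indeed, $G_e^{N+1}$ enters
these coefficients only through its wall value, which the last term of $G_s$
supplies. Thus $\cN_1=O(\delta^N)$ and $\cN_2=O(\delta^{N+1})$.

The first bound in \eqref{bounds} is immediate. The next two follow from it,
because $u_s$, $s_s$ and $v_s/r=-\p_xG_s$ vanish on the wall. In the last
one, both quotients are $O(\delta)$ if $Y\le\delta$. If $Y\ge\delta$, use
$v_s-v_e=O(\delta)$, $u_s-u_e=O(\delta/\varrho)$ and $v_e=O(Y)$.
\end{proof}

\section{Preliminary estimates}\label{sec:prelim}

Write $v_e/u_e=r\,a(x,r^2)$, and extend $a(x,t)$ smoothly to
$\mathbb R\times[0,1]$ with compact support. Solve $2\phi_t=a\phi_x$,
$\phi|_{t=1}=x$, by characteristics and put $t=r^2$. This gives a smooth
radial function on $\overline\Omega$ with $\phi_x>0$ and
$\phi_r=(v_e/u_e)\phi_x$. By \eqref{bounds},
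\begin{equation}\label{align}
 \bb_s=\frac{u_s}{\phi_x}\nabla\phi+O(\delta u_s),\qquad
 \bb_s\cdot\nabla\phi\gtrsim u_s .
\end{equation}
Set
\[
 m=e^{-\lambda\phi},\qquad \|f\|_m=\|\sqrt m\,f\| .
\]
Throughout, $\lambda\ge\lambda_0$ with $\lambda_0$ a large constant, and $\e$
is so small that $\lambda\delta\le1$.

\begin{lemma}[Weighted inequalities]
Let $f$ be smooth and radial, and let $0<\eta\le1$. Then
\begin{align}
 \Bigl\|\int_0^xf\Bigr\|_m&\le L\|f\|_m,\label{Poincare}\\
 \|f/Y\|_m&\lesssim\|f_r\|_m+\lambda\|f\|_m\qquad\text{if }f|_{r=1}=0,\label{Hardy}\\
 \|f\|_m^2&\lesssim\eta\e\|\mathbf 1_{Y<\delta}\sqrt{u_s}\,f_r\|_m^2
     +\eta^{-2}\|u_sf\|_m^2 .\label{interp}
\end{align}
\end{lemma}

\begin{proof}
The first bound holds because $m$ decreases in $x$. The second is Hardy's
inequality in $B_4$, applied to $\sqrt m f$. For the third, note that
$u_s\gtrsim\eta$ where $Y\ge\eta\delta/4$. On $Y<\delta$, the weight $mr^3$
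is comparable to its wall value. Apply
$\int_0^\infty\zeta^2dY\le4\int_0^\infty Y^2\zeta_Y^2dY$ to
$\zeta=f\chi(Y/(\eta\delta))$, and use $Y^2\lesssim\eta\e u_s$ on its
support.
\end{proof}

\begin{lemma}[Transport estimate]\label{lem:transport}
Let $f$ be smooth on $\overline\Omega$, not necessarily radial, with
$f|_{x=0}=f_x|_{x=L}=0$ and
$\bb_s\cdot\nabla f-\e\cA f=R+\p_{\xi_i}R'$. Then
\[
 \|Yf\|_m+\lambda^{-1/2}\delta\|Y\nabla f\|_m
 \lesssim\delta\|f\|_m+\lambda^{-1}\|YR\|_m+\delta^{-1}\|R'\|_m .
\]
\end{lemma}

\begin{proof}
Let $\vartheta=1-r^2\sim Y$ and multiply by $m\vartheta^2f$. The only
boundary term is the transport flux at $x=L$, which is nonnegative. We have
$|\bb_s\cdot\nabla\vartheta|\lesssim\vartheta$, $|\dv\bb_s|\lesssim1$ and
$|\nabla(m\vartheta^2)|\lesssim m\vartheta(1+\lambda\vartheta)$. With
\eqref{align} this gives
\begin{align*}
 \lambda\|\sqrt{u_s}\vartheta f\|_m^2+\e\|\vartheta\nabla f\|_m^2
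 \lesssim{}&\|\vartheta f\|_m^2
   +\e\|\vartheta\nabla f\|_m\bigl(\|f\|_m+\lambda\|\vartheta f\|_m\bigr)\\
 &+\|\vartheta R\|_m\|\vartheta f\|_m
   +\|R'\|_m\bigl(\|\vartheta\nabla f\|_m+\lambda\|\vartheta f\|_m\bigr).
\end{align*}
Use $\vartheta^2\lesssim u_s\vartheta^2+\e$, $\lambda\delta\le1$ and Young's
inequality. For $\lambda_0$ large we obtain
\[
 \lambda\|\vartheta f\|_m^2+\e\|\vartheta\nabla f\|_m^2\lesssim
 \lambda\e\|f\|_m^2+\lambda^{-1}\|\vartheta R\|_m^2+\e^{-1}\|R'\|_m^2 .
 \qedhere
\]
\end{proof}

\section{Linear remainder estimates}\label{sec:linear}

Let $(g,s)\in\sZ$ satisfy \eqref{lin}. For fixed $\e$, Hardy's inequality
gives $\|q\|_{H^2}\le C_\e\|h\|_{H^3}$, so all the norms in
\eqref{stable} and \eqref{Garding} are continuous on $\sZ$. In
Sections~\ref{ss:recovery}--\ref{ss:quotient} we may therefore assume that
$g,s$ are smooth. Then $q$ is smooth, and
\begin{equation}\label{qbc}
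 q|_{r=1}=q|_{x=L}=h_{xx}|_{x=L}=0,\qquad
 q_x=-\frac{u_{s,x}}{u_s}\,q\ \text{ at }x=0 .
\end{equation}
We split the weighted version of $\cD$ into
\begin{gather*}
 A=\|\nabla q\|_m+\|q/Y\|_m,\qquad B=\delta\bigl\|\sqrt{u_s}\,|q|_2\bigr\|_m,\\
 \Sigma=\|Y\cL g\|_m+\|s\|_m+\|\sqrt{u_s}s_x\|_m+\|Ys_r\|_m+\delta\|\nabla s\|_m .
\end{gather*}
Put $\cM=\cD+\cF$. The symbol $\cE$ stands for
\[
 C_\lambda\cM\bigl(\delta\cM+\cF+\|q\|+\|q\|_{x=0}\bigr),
\]
where $C_\lambda$ may change from line to line.

\subsection{Recovery estimates}\label{ss:recovery}

Expanding $h=u_sq$ and using \eqref{bounds}, we find
\[
 |h|/Y+|\nabla h|\lesssim|\nabla q|+|q|/Y,\qquad
 \delta|h|_2\lesssim\delta u_s|q|_2+|\nabla q|+|q|/Y .
\]
Since $g=\int_0^xh$, \eqref{Poincare} gives
\begin{equation}\label{basic}
 \|(h/Y,\nabla h,g/Y,\nabla g)\|_m\lesssim A,\qquad
 \delta\|(|h|_2,\cL g,\cA g)\|_m\lesssim A+B .
\end{equation}

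\begin{lemma}\label{lem:recovery}
We have
\begin{gather}
 \|Y\cL g\|_m\lesssim A+B+\lambda^{-1}\Sigma+C_\lambda\cF,\label{vort}\\
 \delta\|h\|_{H^2}+\|(g,s)\|_\e\lesssim\cM .\label{recovery}
\end{gather}
\end{lemma}

\begin{proof}
The function $\omega=\cA g$ satisfies $\omega|_{x=0}=\omega_x|_{x=L}=0$ and
\begin{equation}\label{omega}
 \bb_s\cdot\nabla\omega-\e\cA\omega=R
 :=-F_1-\bb[g]\cdot\nabla\cA G_s-2\p_x(s_ss)-\bb_e\cdot\nabla(\beta g).
\end{equation}
By \eqref{bounds},
$\varrho|\bb[g]\cdot\nabla\cA G_s|\lesssim|g|+|g_r|+|h|/Y$. Hence
$\|\varrho R\|_m\lesssim A+\Sigma+\|F_1\|_m$.
Lemma~\ref{lem:transport}, \eqref{basic} and $\cL g=\omega-h_x$ give
\eqref{vort}.

Now take $\lambda=\lambda_0$. The same lemma gives
$\delta\|Y\nabla\omega\|\lesssim\cM$, and we also have
$\delta\|R\|\lesssim\cM$. By \eqref{basic} and elliptic regularity in $B_4$,
$\delta\|g\|_{H^2}\lesssim\delta\|h\|_{H^2}\lesssim\cM$. Equation
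\eqref{omega} then yields
\[
 \e\|g\|_{H^4}\lesssim\e\|\cA\omega\|
 \lesssim\|\cA h\|+\|Y\omega_r\|+\|R\|\lesssim\delta^{-1}\cM .
\]
The coupling term in the swirl equation satisfies
\begin{equation}\label{Q}
 Q:=\dv(s_s\bb[g])=(2g+Dg)s_{s,x}-h(2s_s+Ds_s),\qquad \|Q/u_s\|_m\lesssim A .
\end{equation}
The second equation of \eqref{lin} therefore gives
$\e\|s\|_{H^2}\lesssim\e\|\cA s\|\lesssim\cM$. Finally,
$\delta\|s\|_{H^1}\le\cD$.
\end{proof}

\subsection{Scalar swirl estimates}

\begin{lemma}\label{lem:swirl}
If $\lambda_0$ is large, then $\Sigma^2\lesssim A^2+B^2+\cE$.
\end{lemma}

\begin{proof}
The equation is
\begin{equation}\label{swirl}
 u_ss_x+v_ss_r+\frac{2v_s}{r}s-\e\cA s=F_2-Q .
\end{equation}
Multiply it by $ms$. Use \eqref{align}, \eqref{Q} and
$|v_s/r|\lesssim u_s$. The terms $\e(\nabla s,s\nabla m)$ and $(F_2,ms)$ are
bounded by $\cE$. We obtain
\begin{equation}\label{S0}
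 \lambda\|\sqrt{u_s}s\|_m^2+\e\|\nabla s\|_m^2\lesssim\lambda^{-1}A^2+\cE .
\end{equation}
By \eqref{interp} with $\eta=1$, this implies $\|s\|_m^2\lesssim A^2+\cE$.

Next multiply \eqref{swirl} by $ms_x$. The boundary conditions give
\[
 -\e(\cA s,ms_x)=\frac\e2(m,s_r^2)_{x=L}+\frac\e2(m,s_x^2)_{x=0}
   +O(\lambda\e\|\nabla s\|_m^2).
\]
Also $|v_s|\lesssim u_s(Y+\delta)$ and
$|(F_2,ms_x)|\le C_\lambda\cF\cD$. Together with \eqref{Q} and \eqref{S0},
this gives
\begin{equation}\label{S1}
 \|\sqrt{u_s}s_x\|_m^2\lesssim\|Ys_r\|_m^2+A^2+\cE .
\end{equation}

Finally, apply Lemma~\ref{lem:transport} to $f=\p_{\xi_i}s$, with $R'=F_2$
and
\[
 R=-(\p_{\xi_i}\bb_s)\cdot\nabla s-\p_{\xi_i}\Bigl(\frac{2v_s}rs+Q\Bigr).
\]
Since $\p_r(2g+Dg)=r\cL g$, the bounds \eqref{bounds} give
\[
 Y|R|\lesssim u_s|s_x|+Y|s_r|+|s|+Y|\cL g|+|g|+|g_r|+|h_r|+|h|/Y .
\]
Therefore
\begin{equation}\label{S2}
 \|Ys_r\|_m\lesssim\delta\|\nabla s\|_m+\lambda^{-1}(A+\Sigma)+C_\lambda\cF .
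\end{equation}
Estimates \eqref{vort} and \eqref{S0}--\eqref{S2} give
$\Sigma^2\lesssim A^2+B^2+\lambda^{-2}\Sigma^2+\cE$. The term
$\lambda^{-2}\Sigma^2$ is absorbed.
\end{proof}

\subsection{The quotient estimate}\label{ss:quotient}

\begin{lemma}\label{lem:quotient}
We have $B^2+\lambda\|u_s\nabla q\|_m^2\lesssim(A+B+\Sigma)A+\cE$.
\end{lemma}

\begin{proof}
Write $I\succeq I'$ if $I\ge I'-C(A+B+\Sigma)A-\cE$, with $C$ independent of
$\lambda$. Write $I\simeq I'$ if this holds in both directions. In
particular, integrals bounded by $C_\lambda\cM\|q\|$ or by
$C_\lambda\delta\cM^2$ are $\simeq0$.

We have $u_s\cA h-h\cA u_s=\dv(u_s^2\nabla q)$ and
$\cA u_s-D\cA G_s=2(\cA+\cL)G_s$. The first equation of \eqref{lin} is thus
\begin{equation}\label{qeq}
 \dv(u_s^2\nabla q)-\e\cA^2g+v_sh_{xr}+v_s\p_r\cL g
 +(2g+Dg)\p_x\cA G_s+J=-F_1,
\end{equation}
where $J=2h(\cA+\cL)G_s+2\p_x(s_ss)+\bb_e\cdot\nabla(\beta g)$. We multiply
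\eqref{qeq} by $\varphi_x$, where $\varphi=mq$.

Let $\p_r^*a=a_r+3a/r$. If $a/r$ is smooth, integration in $r$ gives
\begin{equation}\label{ibp}
 (aq_x,q_{xr})=-\tfrac12(\p_r^*a,q_x^2),\qquad
 (aq_r,\cL q)=\tfrac12(a,q_r^2)_{r=1}-\tfrac12(a_r-3a/r,q_r^2).
\end{equation}

\smallskip\noindent\textit{Step 1: the Rayleigh term.}
We have
\[
 \nabla\varphi_x=m\bigl(\nabla q_x-\lambda\phi_x\nabla q-\lambda q_x\nabla\phi\bigr)
   +q\nabla m_x .
\]
Integrate the divergence by parts, and then integrate
$mu_s^2\nabla q\cdot\nabla q_x$ in $x$. This gives
\begin{align*}
 (\dv(u_s^2\nabla q),\varphi_x)\simeq{}&
 \lambda\int_\Omega mu_s^2\Bigl(\tfrac12\phi_x|\nabla q|^2
     +q_x\nabla\phi\cdot\nabla q\Bigr)\\
 &+\Bigl[\int_{B_4}u_s^2\bigl(\tfrac12m(q_x^2-q_r^2)+m_xqq_x\bigr)\Bigr]_{x=0}^{x=L}.
\end{align*}
By \eqref{qbc}, the contribution of $x=L$ is nonnegative, and that of $x=0$
is at least $-C_\lambda\|q\|_{x=0}^2$. Since $\|q\|_{x=0}\lesssim\cD$,
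\begin{equation}\label{step1}
 (\dv(u_s^2\nabla q),\varphi_x)\succeq
 \lambda\int_\Omega mu_s^2\Bigl(\tfrac12\phi_x|\nabla q|^2
     +q_x\nabla\phi\cdot\nabla q\Bigr).
\end{equation}

\smallskip\noindent\textit{Step 2: the viscous term.}
Write $\cA^2g=h_{xxx}+2\cL h_x+\cL^2g$. Using \eqref{qbc} and $g|_{x=0}=0$,
we obtain
\begin{align*}
 -(\cA^2g,\varphi_x)={}&(h_{xx},\varphi_{xx})+2(h_{xr},\varphi_{xr})
   +(\cL h,\cL\varphi)\\
 &-(\cL h,\varphi_r)_{r=1}+(h_{xx},\varphi_x)_{x=0}.
\end{align*}
By \eqref{recovery},
$\|h_{xx}\|_{x=0}^2\le2\|h_{xx}\|\|h_{xxx}\|\lesssim\e^{-2}\cM^2$. Since
$|\varphi_x|\le C_\lambda|q|$ at $x=0$, we get
$\e(h_{xx},\varphi_x)_{x=0}\simeq0$. On the wall $\cL h=2u_{s,r}q_r$, so the
wall term equals $-2(mu_{s,r},q_r^2)_{r=1}$.

Consider the three interior terms, multiplied by $\e$. When a derivative
falls on $m$, the result is at most
$C_\lambda\e\|h\|_{H^2}\|q\|_{H^1}\le C_\lambda\delta\cM^2$. In the other
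terms expand $h=u_sq$. Those containing $u_{s,x}$ or $u_{s,xx}$ are
$O(\delta AB)$. What remains is $B^2$ plus
\[
 2\e(mu_{s,r}q_x,q_{xr})+2\e(mu_{s,r}q_r,\cL q)
 +2\e(mu_{s,xr}q,q_{xr})+\e(mq\cL u_s,\cL q).
\]
Apply \eqref{ibp} to the first two terms. The last two equal
\[
 -2\e\bigl(\p_r^*(mu_{s,xr}q),q_x\bigr)-\e\bigl(\p_r(mq\cL u_s),q_r\bigr).
\]
By \eqref{bounds} and $\lambda\delta\le1$, every interior term so obtained is
$O(A^2)$. The only new boundary term is $\e(mu_{s,r},q_r^2)_{r=1}$. Since
$u_{s,r}\le0$ on the wall,
\begin{equation}\label{step2}
 -\e(\cA^2g,\varphi_x)\simeq B^2-\e(mu_{s,r},q_r^2)_{r=1}\ge B^2 .
\end{equation}

\smallskip\noindent\textit{Step 3: radial transport.}
By \eqref{bounds}, the functions $\p_r(u_sv_s)$, $v_s/r$, $\p_r^*v_s$,
$\p_r^*v_{s,x}$ and $Y\p_r\p_r^*v_s$ are bounded, and
\[
 |v_sh_{xr}-u_sv_sq_{xr}|+|v_s\cL h-u_sv_s\cL q|\lesssim|\nabla q|+|q|/Y .
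\]
Using \eqref{ibp}, we find
\[
 (v_sh_{xr},\varphi_x)\simeq(u_sv_sq_{xr},mq_x+m_xq)
 \simeq\lambda\int_\Omega mu_sv_s\bigl(\tfrac12\phi_rq_x^2+\phi_xq_xq_r\bigr).
\]
In the other term integrate in $x$ and then in $r$. There are no boundary
terms, so
\[
 (v_s\p_r\cL g,\varphi_x)=(v_s\cL h,\varphi_r)+(\cL h,\varphi\,\p_r^*v_s)
   +\bigl(\cL g,\p_r^*(v_{s,x}\varphi)\bigr).
\]
The second term equals $-(h_r,\p_r(\varphi\,\p_r^*v_s))\simeq0$. The third is
bounded by $C\int Y|\cL g|(|\varphi_r|+|\varphi|/Y)\simeq0$. For the first,
\eqref{ibp} gives
\[
 (v_s\cL h,\varphi_r)\simeq(u_sv_s\cL q,mq_r+m_rq)
 \simeq\tfrac32\lambda\int_\Omega mu_sv_s\phi_rq_r^2 .
\]
The sum of these contributions and the right side of \eqref{step1} is
\begin{equation}\label{step3}
 \lambda\int_\Omega mu_s\Bigl(\tfrac12(\bb_s\cdot\nabla\phi)|\nabla q|^2
   +(\bb_s\cdot\nabla q)(\nabla\phi\cdot\nabla q)\Bigr)
 \gtrsim\lambda\|u_s\nabla q\|_m^2 .
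\end{equation}
The inequality follows from \eqref{align}, which shows that the second
product is at least $-C\delta u_s|\nabla q|^2$.

\smallskip\noindent\textit{Step 4: the remaining terms.}
We have $\|J\|_m\lesssim A+\Sigma$, so $(J+F_1,\varphi_x)\simeq0$. One
integration in $x$, with $|\p_x^j\cA G_s|\lesssim1/Y$, gives
\[
 \bigl|\bigl((2g+Dg)\p_x\cA G_s,\varphi_x\bigr)\bigr|
 \lesssim\|(g,g_r,h,h_r)\|_m\|q/Y\|_m\lesssim A^2 .
\]
The lemma follows from \eqref{step1}--\eqref{step3}.
\end{proof}

\begin{proposition}[G\aa rding inequality]\label{prop:Garding}
For every $L<x_*$ and every $\beta$, estimate \eqref{Garding} holds for all
small $\e$.
\end{proposition}

\begin{proof}
Lemmas~\ref{lem:swirl} and~\ref{lem:quotient} and Young's inequality give
\[
 B^2+\lambda\|u_s\nabla q\|_m^2\lesssim A^2+\cE .
\]
Apply \eqref{Hardy} to $q$, and \eqref{interp} to $q_x$ and $q_r$. The proof
of \eqref{interp} uses smoothness only near the wall, where
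$q_{rr}=\cL q-3q_r/r$. We get
\[
 A^2\lesssim\eta B^2+\eta^{-2}\|u_s\nabla q\|_m^2+\cE
 \lesssim(\eta+\eta^{-2}\lambda^{-1})A^2+\cE .
\]
Take $\eta=\lambda^{-1/3}$ and fix $\lambda$ large. Then
$A^2+B^2+\Sigma^2\le\cE$. Now $m\sim1$, so
\[
 \cD^2\lesssim(\cD+\cF)\bigl(\delta\cD+\cF+\|q\|+\|q\|_{x=0}\bigr).
\]
Since $\|q\|_{x=0}^2\le2\|q\|\|q_x\|\le2\|q\|\cD$, Young's inequality gives
\eqref{Garding} for small $\delta$.
\end{proof}

\subsection{The inviscid limit of the linear problem}

\begin{lemma}\label{lem:limit}
Let $f\in H^1(\Omega)$ be radial with $f|_{x=0}=0$. Let $\e_n\to0$, and let
$(g_n,s_n)\in\sZ$ solve \eqref{lin} with $\cD$ bounded. Suppose that
$F_{1,n}\to-\bb_e\cdot\nabla f$ and $F_{2,n}\to0$ in $L^2$. Then, along a
subsequence, $q_n\to g_x/u_e$ in $L^2$, where $g\in\sH$ and
$(\cA+\cV+\beta)g=f$.
\end{lemma}

\begin{proof}
The functions $q_n,h_n,g_n$ are bounded in $H^1(\Omega)$. Along a subsequence
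they converge weakly in $H^1$ and strongly in $L^2$ to $q$, $g_x$ and $g$,
with $g_x=u_eq$. The conditions $g|_{x=0}=g|_{r=1}=g_x|_{x=L}=0$ pass to the
limit. On each set $\{Y>\eta\}$, $\eta>0$, we may also assume that
$\omega_n=\cA g_n\rightharpoonup\cA g$ in $L^2$ and $s_n\rightharpoonup s$ in
$H^1$, with $s|_{x=0}=0$. On these sets $(G_s,s_s)\to(G_e^0,S_e^0)$ with all
derivatives, by \eqref{approx}.

By \eqref{factor}, the limit of the swirl equation is
$\dv((s-\Gamma'g)\bb_e)=0$. So $r^2(s-\Gamma'g)$ is constant along $\bb_e$.
It vanishes at $x=0$, and hence $s=\Gamma'g$. By \eqref{factor} again, the
right side $R_n$ of \eqref{omega} converges weakly in $L^2(\{Y>\eta\})$ to
\[
 \bb_e\cdot\nabla f_*,\qquad f_*=f-(\cV+\beta)g,\qquad f_*|_{x=0}=0 .
\]

It remains to pass to the limit in \eqref{omega} without losing the inlet
condition. Let $\zeta$ be smooth on $\overline\Omega$ and zero near the wall
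and the outlet. Put $E=\exp(-u_s(0,r)x/\e)$ and test \eqref{omega} with
$\zeta_n=\zeta(1-E)$. Both $\omega_n$ and $\zeta_n$ vanish at $x=0$, so
\[
 (R_n,\zeta_n)=-\bigl(\omega_n,\dv(\zeta_n\bb_s)+\e\cA\zeta_n\bigr).
\]
We have $u_sE_x+\e E_{xx}=\e^{-1}u_s(0,r)\bigl(u_s(0,r)-u_s\bigr)E$.
Therefore
\[
 |\dv(\zeta E\bb_s)+\e\cA(\zeta E)|\le C_\zeta(1+x/\e)e^{-cx/\e},
\]
and the right side tends to zero in $L^2$. In the limit we obtain
\[
 \bigl(\cA g-f_*,\dv(\zeta\bb_e)\bigr)=0 .
\]
Every function in $C_c^\infty(\Omega)$ has the form $\dv(\zeta\bb_e)$ with
such a $\zeta$, as one sees by integrating along $\bb_e$ backward from
$x=L$. Hence $\cA g=f_*$. Finally, $g_x\in H^1$ and
$\cL g=f_*-g_{xx}\in L^2$, so $g\in\sH$.
\end{proof}

\begin{proposition}[Coupled linear estimate]\label{prop:stable}
If $\cA+\cV+\beta$ is injective on $\sH$, then for small $\e$ the system
\eqref{lin} has a unique solution in $\sZ$ for all radial
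$F_1,F_2\in L^2$, and \eqref{stable} holds uniformly in $\e$. If it is not
injective, \eqref{stable} does not hold uniformly along any sequence
$\e\to0$.
\end{proposition}

\begin{proof}
For fixed $\e$, the operator in \eqref{lin} is a compact perturbation of the
isomorphism $(g,s)\mapsto\e(\cA^2g,-\cA s)$. So it is invertible whenever
\eqref{stable} holds.

Assume injectivity. By \eqref{recovery} it suffices to prove
$\cD\lesssim\cF$. If this fails, there are solutions with $\e_n\to0$,
$\cD=1$ and $\cF\to0$. Proposition~\ref{prop:Garding} gives
$\|q_n\|\gtrsim1$. Lemma~\ref{lem:limit} with $f=0$ gives $q_n\to0$ along a
subsequence, a contradiction.

Now let $f\in\sH$ be a nonzero element of the kernel, and suppose that
\eqref{stable} holds uniformly along $\e_n\to0$. Solve \eqref{lin} with
$F_1=-\bb_e\cdot\nabla f$ and $F_2=0$. Then $\cD$ is bounded, and
Lemma~\ref{lem:limit} gives $g\in\sH$ with $(\cA+\cV+\beta)g=f$. Pairing with
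$f$ yields $\|f\|^2=0$, a contradiction.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:outlet}}

\begin{lemma}\label{lem:nonlinear}
Let $N\ge5$, and let $\cA+\cV+\beta$ be injective on $\sH$. There is $c>0$
such that, for small $\e$, the system
\begin{equation}\label{nonlinear}
 \cN_1(G_s+g,s_s+s)=\bb_e\cdot\nabla(\beta g),\qquad \cN_2(G_s+g,s_s+s)=0
\end{equation}
has exactly one solution in $\sZ$ with $\|(g,s)\|_\e\le c\delta^{9/2}$. It
satisfies
\begin{equation}\label{sup}
 \|g\|_{W^{1,\infty}}\lesssim\delta^{N-5/2},\qquad
 \|rs\|_\infty\lesssim\delta^{N-2}.
\end{equation}
\end{lemma}

\begin{proof}
System \eqref{nonlinear} is \eqref{lin} with
\[
 (F_1,F_2)=-\cN(G_s,s_s)+\mathcal Q(g,s),\qquad
 \mathcal Q=\bigl(\bb[g]\cdot\nabla\cA g+\p_x(s^2),\,-\dv(s\bb[g])\bigr).
\]
Let $n=\|(g,s)\|_\e$. Agmon's inequality in five dimensions and interpolation
give
\[
 \|g\|_{W^{1,\infty}}\lesssim\|g\|_{H^2}^{1/4}\|g\|_{H^4}^{3/4}
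 \lesssim\delta^{-5/2}n,\qquad \|g\|_{H^3}\lesssim\delta^{-2}n .
\]
Moreover,
\[
 \|ss_x\|\le\|s\|_{L^{10}}\|s_x\|_{L^{5/2}}\lesssim\delta^{-4}n^2,\qquad
 \|\dv(s\bb[g])\|\lesssim\|g\|_{W^{1,\infty}}\|s\|_{H^1}\lesssim\delta^{-7/2}n^2 .
\]
Hence $\cF[\mathcal Q]\lesssim\delta^{-9/2}n^2$, and the associated bilinear
map obeys the same bound.

Insert $(g,s)$ in the source and solve \eqref{lin} by
Proposition~\ref{prop:stable}. By \eqref{approx}, the result has norm at most
$C(\delta^N+\delta^{-9/2}n^2)$. On the ball $n\le c\delta^{9/2}$ this map has
Lipschitz constant at most $Cc$. Since $N\ge5$, it is a contraction of that
ball if $c$ and then $\e$ are small. Its fixed point has
$n\lesssim\delta^N$, which gives the first bound in \eqref{sup}. For the
second, Sobolev's inequality in three dimensions and Hardy's inequality in
$B_4$ give
\[
 \|rs\|_\infty\lesssim\|rs\,\be_\theta\|_{H^2(\mathcal C_L)}
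 \lesssim\|s\|_{H^2}+\|r^{-1}(s,\nabla s)\|
 \lesssim\|s\|_{H^2}\lesssim\delta^{N-2}.\qedhere
\]
\end{proof}

By interior elliptic regularity, the solution is smooth in $\Omega$. The
field $\bU=\bU[G_s+g,s_s+s]$ is therefore smooth inside the pipe, including
the axis. It is divergence free and vanishes on the wall. In any segment of
the pipe where $\beta=0$, its momentum residual is curl free and hence a
gradient. Thus $\bU$ solves \eqref{NS} there.

\begin{proof}[Proof of Theorem~\ref{thm:outlet}]
Take $\beta=0$. The assertions about \eqref{stable} are
Proposition~\ref{prop:stable}. If $L$ is not resonant,
Lemma~\ref{lem:nonlinear} gives existence and uniqueness. The boundary
conditions in $\sZ$ give \eqref{inlet} and \eqref{outlet}, and \eqref{sup}
gives \eqref{error}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Recall that the profiles are defined on $[0,L']$, where $L<L'<x_*$. Apply
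Lemma~\ref{lem:detune} in the pipe of length $L'$, with $\beta_0$ supported
in $L<x<L'$. This gives a function $\beta$, independent of $\e$ and zero for
$x\le L$, such that $\cA+\cV+\beta$ is injective. Apply
Lemma~\ref{lem:nonlinear} with length $L'$ and restrict the resulting field
to $\mathcal C_L$. It satisfies \eqref{NS}, \eqref{inlet} and \eqref{error}.
Finally, \eqref{ansatz} gives
\[
 \bU[G_s,s_s]=\mathbf u_e+(\bar u-U_w)\be_x+(\bar S-\kappa)\be_\theta+O(\delta)
\]
uniformly in $\mathcal C_L$. Together with \eqref{error}, this proves
\eqref{leading}.
\end{proof}

\end{document}
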